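\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\def\CPb{\overline{\mathbb{CP}^2}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\inter{\mathop{\rm int}\nolimits}
\def\co{\colon\thinspace}

\begin{document}
\title{Borel complete smoothings via torus twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the smoothings of a single topological 4-manifold can be as hard to classify as arbitrary countable structures. The manifold is $\C^2$ blown up at an infinite closed discrete set. To each countably infinite tree we assign a smoothing of it, so that two of these smoothings are diffeomorphic exactly when the trees are isomorphic. It follows that the diffeomorphism relation on its smoothings is Borel complete, which is the largest possible complexity. The construction uses a torus twist on one of Gompf's corks to produce an exotic open 2-handle, and then runs infinitely many topological spheres over each copy of that handle.
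\end{abstract}
\maketitle

\section{Introduction}

A topological 4-manifold can carry many smoothings, and the difference between two of them can often be confined to a contractible piece. Akbulut \cite{A} gave the first example of such a {\em cork twist}. In 2016, Gompf \cite{G1}, \cite{G2} obtained corks of infinite order from a simple mechanism: a twist along a torus in the boundary of the cork performs a Dehn surgery on a 3-manifold hidden in the ambient space. Noncompact manifolds have still more smoothings. Taubes \cite{T1} found continuum many on $\R^4$, and large families are now known on many other open manifolds (see \cite{Gm}). No manifold has more than continuum many smoothings, so counting can go no further. What remains is to determine how hard they are to classify.

Descriptive set theory makes this question precise. An equivalence relation $E$ is {\em Borel reducible} to $E'$ if there is a Borel map $\varphi$ with $xEy$ if and only if $\varphi(x)E'\varphi(y)$. A relation is {\em Borel complete} if the isomorphism relation of every class of countable structures (groups, fields, graphs and so on) is Borel reducible to it \cite{FrS}. Bergfalk and Smythe \cite{BS} recently placed the classification of manifolds in this framework, leaving open the complexity of the smoothings of a fixed topological 4-manifold. They report two lower bounds due to Gompf and Panagiotopoulos. For $\R^4$, the diffeomorphism relation is at least as complex as $E_0$, eventual equality of binary sequences. For a certain other 4-manifold, it is at least as complex as $=^+$, equality of countable sets of reals. To our knowledge these are the best previous bounds. Both $E_0$ and $=^+$ are Borel relations, so they lie strictly below the Borel complete ones. The present paper determines the complexity exactly for the manifold
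$$M=\R^4\,\#\,\infty\CPb$$
obtained by blowing up $\C^2$ at an infinite closed discrete set. This manifold is simply connected and has one end. We assign a smoothing $M_T$ of $M$ to each countably infinite tree $T$, and prove that $M_T$ and $M_{T'}$ are diffeomorphic if and only if $T$ and $T'$ are isomorphic (Theorem~\ref{main}). Consequently, {\em diffeomorphism of smoothings of $M$ is Borel complete}, and the classification of all smooth 4-manifolds is Borel reducible to it (Corollary~\ref{complete}).

Section~\ref{Twists} recalls Gompf's construction. In Section~\ref{Handle} we apply it to a 4-manifold built from a two-component unlink. The torus twist turns the unlink into a Whitehead link, and the manifold becomes symplectic. The splitting sphere of the unlink survives topologically but not smoothly, and a neighborhood of it yields an exotic open 2-handle $H$. Section~\ref{Trees} builds $M_T$ from one copy of $H$ for each vertex of $T$. Each exceptional sphere of $M$ runs over one or two of these handles. Topologically the handles are standard, so the tree is invisible. Smoothly, a signed sum of exceptional classes can be represented by a sphere only if its passages over each handle cancel. Section~\ref{Spheres} proves this and recovers the tree from it. The final section translates the result into the language of Borel reducibility.

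\begin{remarks}
(a) Several ingredients are borrowed. Building smoothings of open manifolds from exotic 2-handles, and distinguishing them by the genera of homology classes, is the method of Gompf's paper \cite{Gm}, which uses Casson handles. Studying an infinite union of pieces by embedding its compact subsets in simpler manifolds is also standard, as in \cite{Gm} and \cite{DHHRS}. The new point is to encode relations among homology classes by making them share a handle. It seems likely that a suitable Casson handle could replace $H$. The torus twist has the advantage of supplying a closed symplectic ambient manifold from the outset.

(b) Our proof uses the homology of $M$ in an essential way. It does not determine the complexity of the smoothings of $\R^4$.
\end{remarks}

Manifolds are oriented, and they and their submanifolds are smooth unless we say otherwise. Homology has integer coefficients, and we identify it with cohomology by Poincar\'e duality in closed manifolds. Trees are connected graphs without cycles, and their vertices may have infinite degree.

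\section{Torus twists}\label{Twists}

Let $I=[-1,1]$. Suppose a 3-manifold contains a thickened torus $S^1\times I\times c$, where $c$ is a circle.

\begin{de}
The {\em torus twist parallel to $c$} is the product of the identity on $S^1$ with a Dehn twist on the annulus $I\times c$, extended by the identity over the rest of the 3-manifold.
\end{de}

Now let $E$ be a 3-manifold, and let $\Sigma\subset\inter E$ be a punctured torus with boundary $c$ and product neighborhood $I\times\Sigma$. Cutting $E$ along the annulus $I\times c$ and regluing by a Dehn twist performs $\pm1$-surgery on $c$, relative to the framing given by $\Sigma$. Hence, cutting $S^1\times E$ along $S^1\times I\times c$ and regluing by the torus twist performs the same surgery at every level. Gompf's idea is to place this hypersurface in the boundary of a contractible manifold. To state his result, choose circles $a,b\subset\Sigma$ that meet transversely once, a point $p\in\inter\Sigma-(a\cup b)$, and distinct points $\theta_a,\theta_b\in S^1$. Let $Y=S^1\times I\times\Sigma$.

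\begin{prop}[Gompf {\cite[Section 2]{G1}}, see also {\cite[Section 3]{G2}}]\label{cork}
Suppose $S^1\times E$ is embedded in a 4-manifold $X$. Suppose that the three circles
$$\{\theta_a\}\times\{-1\}\times a,\qquad\{\theta_b\}\times\{1\}\times b,\qquad S^1\times\{1\}\times\{p\}$$
bound disjoint disks in $X-\inter Y$, each with framing $-1$ relative to the product framing in $\partial Y$. Then every neighborhood of the union of $Y$ and these disks contains a compact contractible 4-manifold $C$ with $S^1\times I\times c\subset\partial C$.
\end{prop}

The manifold $C$ is the cork denoted by $C(1,1;-1)$ in \cite{G1}, \cite{G2}. It is made by adding neighborhoods of the three disks to $Y$ as 2-handles, and then drilling out the first two cores after extending them across the $I$ factor.

Let $X'$ be obtained from $X$ by regluing $C$ with the torus twist. By the preceding discussion, $X'$ is also obtained by replacing $S^1\times E$ with $S^1\times E'$, where $E'$ is the surgered 3-manifold. Every diffeomorphism of $\partial C$ extends to a homeomorphism of $C$, by Freedman \cite{F}. Thus, there is a homeomorphism
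$$h\co X\to X'$$
that is the identity outside $C$.

\section{An exotic 2-handle}\label{Handle}

Let $J$ be the complement of an open tubular neighborhood of a regular fiber in an elliptic $K3$ surface. It is simply connected with $b^+(J)=2$. Its boundary is the product of the fiber $S^1\times S^1$ with a base circle. Each circle factor of the fiber has twelve parallel copies in $\partial J$ that are vanishing cycles. These bound mutually disjoint disks in $J$ with framing $-1$, which we call {\em thimbles}. (See \cite[Chapter 8]{GS}.)

Draw the Borromean rings as the three ellipses
\begin{align*}
c&=\{z=0,\ x^2/4+y^2=1\},\\
L_1&=\{y=0,\ x^2+z^2/4=1\},\\
L_2&=\{x=0,\ y^2/4+z^2=1\}.
\end{align*}
Let $E_0$ be the exterior of the unlink $L_1\cup L_2$. Surgery on $c$ with coefficient $\pm1$ changes $E_0$ into the exterior $E_1$ of a Whitehead link. Since $c$ has linking number zero with each $L_i$, the surgery preserves the meridians $\mu_i$ and longitudes $\lambda_i$. For $k=0,1$, let
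$$X_k=(S^1\times E_k)\cup J_1\cup J_2,$$
where $J_i$ is a copy of $J$ glued to the $i^{\rm th}$ boundary component. We match $S^1$ and $\mu_i$ with the two factors of the fiber, and $\lambda_i$ with the base circle. This is the link surgery of Fintushel and Stern \cite{FS}.

The Whitehead link is fibered. Hence, filling $E_1$ along both longitudes gives a surface bundle $N$ over the circle, in which the two core circles are sections. By Thurston \cite{Th}, $S^1\times N$ has a symplectic form for which the products of $S^1$ with these sections are symplectic tori. We choose the orientations in the gluing maps so that $X_1$ is the symplectic sum \cite{Gs} of $S^1\times N$ with two $K3$ surfaces along these tori. Then $X_1$ is symplectic, and a regular fiber $F\subset\inter J_1$ is a symplectic torus of square zero.

\begin{prop}\label{twist}
The manifold $X_1$ is obtained from $X_0$ by a torus twist on a contractible submanifold $C$. The manifold $X_0$ contains a sphere $S$ of square zero and a sphere $R$ meeting it transversely once. The fiber $F$ can be chosen disjoint from $C\cup S\cup R$, and $X_1-F$ is simply connected.
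\end{prop}

\begin{proof}
The flat disk bounded by $c$ misses $L_2$ and meets $L_1$ in the two points $(\pm1,0,0)$. Remove these intersections with a tube around the upper half of $L_1$. The result is a punctured torus $\Sigma\subset E_0$ bounded by $c$.

Let $a$ be a meridian of the tube. An annulus inside the tube joins $a$ to $\mu_1$. Let $b$ run along the tube and back along the $x$-axis, so that it bounds a slightly shrunken copy of the upper half of the flat disk of $L_1$. This half disk meets $L_2$ only at $(0,0,1)$, so it gives an annulus joining $b$ to $\mu_2$. The two annuli leave $\Sigma$ on opposite sides, and have disjoint interiors missing $\Sigma$. Each carries the framing induced by $\Sigma$ to the framing induced by $\partial E_0$. Choose a point $p\in\Sigma$ near $b$, and an arc from $p$ to $\partial E_0$ that runs beside the second annulus.

Place the two annuli at the levels $\theta_a$ and $\theta_b$, and take the product of the arc with $S^1$. We obtain three disjoint annuli from $\partial Y$ to vanishing cycles in $\partial J_1\cup\partial J_2$. Capping them with disjoint thimbles gives the disks required by Proposition~\ref{cork}. This produces $C$, and the twist changes $E_0$ to $E_1$.

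Let $S$ be a splitting sphere of the unlink, placed at one level of $S^1\times E_0$. Choose an arc in $E_0$ that joins the two boundary components and crosses the splitting sphere once. Its product with $S^1$, capped with a thimble at each end, is the sphere $R$. Inside $J_1$, the set $C\cup S\cup R$ lies in a small neighborhood of two thimbles, so we can choose $F$ to miss it.

Finally, $J_1-F$ fibers over a punctured disk, so its fundamental group is carried by $\partial J_1$. Thus, $\pi_1(X_1-F)$ is a quotient of $\pi_1(S^1\times E_1)$. The thimbles kill the $S^1$ factor and both meridians, and these normally generate the latter group.
\end{proof}

The sphere $S$ is homologically essential, so it does not lie in $C$. Write $S$ as a union $D_+\cup D_-$ of two disks with common boundary, where $D_-$ is a small disk missing $C$. Identify a thin open tubular neighborhood of $S$ with $S^2\times\R^2$. We take it so thin that its closure misses $F$, and that $C$ misses the part lying over a neighborhood of $D_-$. The homeomorphism $h\co X_0\to X_1$ restricts to a topological embedding
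$$\eta\co S^2\times\R^2\to X_1,$$
which is a smooth embedding over that neighborhood of $D_-$.

\begin{de}
Let $H=\eta(D_+\times\R^2)$, with the smooth structure inherited from $X_1$.
\end{de}

Identifying $D_+$ with $D^2$, we have a homeomorphism $\eta\co D^2\times\R^2\to H$ that is a diffeomorphism on a closed product collar of the boundary. We use it to identify $\partial H$ with $S^1\times\R^2$. We will need to fit many copies of $H$ into one closed manifold.

\begin{prop}\label{closed}
For every finite set $V$ there is a closed, simply connected, symplectic 4-manifold $Z$ with $b^+(Z)>1$, containing disjoint copies $\eta_v(S^2\times\R^2)$, $v\in V$, of the smooth manifold $\eta(S^2\times\R^2)$. The classes $s_v=[\eta_v(S^2\times\{0\})]$ are linearly independent, and $s_v\cdot s_w=0$ for all $v,w\in V$.
\end{prop}

\begin{proof}
Start with a $K3$ surface and choose one regular fiber for each $v\in V$. At each of these fibers, form the symplectic sum with a copy of $X_1$ along $F$, after rescaling the form on that copy. The result $Z$ contains a copy of $J$, so $b^+(Z)>1$. The fundamental group of the complement of the chosen fibers in the $K3$ surface is normally generated by their meridians. Since $X_1-F$ is simply connected, so is $Z$. Each copy of $X_1-F$ contains the image of $\eta$ and the topological sphere $h(R)$. If $r_v$ is the class of the latter, suitably oriented, then $s_v\cdot s_w=0$ and $s_v\cdot r_w=\delta_{vw}$.
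\end{proof}

\section{Smoothings from trees}\label{Trees}

Let $T$ be a countably infinite tree. A {\em label} of $T$ is either an edge of $T$, or a pair $(v,i)$ with $v$ a vertex and $i\in\N$. We call the latter a {\em vertex label at $v$}. For a label $x$, let $\partial x$ be the set of its two endpoints if $x$ is an edge, and let $\partial x=\{v\}$ if $x=(v,i)$. Each vertex lies in $\partial x$ for infinitely many $x$.

For $n\in\N$, let $D_n\subset\R^2$ be the closed disk of radius $\frac13$ centered at $p_n=(n,0)$. We call the solid tori $S^1\times D_n\subset\partial H$ the {\em ports} of $H$, and parametrize them by translating and scaling the second factor.

Let $Q$ be the disk bundle over $S^2$ with Euler number $-1$. Fix orientation-preserving trivializations $D^2\times D^2$ of $Q$ over two disjoint disks. For $j=1,2$, let $Q_j$ be obtained by deleting $\inter D^2\times D^2$ from $j$ of these. Then $Q_1$ and $Q_2$ are disk bundles over a disk and an annulus, respectively, and $\partial Q_j$ contains $j$ parametrized solid tori. Such a bundle is determined, together with these parametrizations, by its relative Euler number. In particular, $Q_2$ has a self-diffeomorphism that interchanges its two parametrized solid tori.

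\begin{de}\label{MT}
Take a copy $H_v$ of $H$ for each vertex $v$ of $T$. For each label $x$, take a copy $Q_x$ of $Q_j$, where $j=|\partial x|$. At each vertex $v$, choose a bijection between the ports of $H_v$ and the labels $x$ with $v\in\partial x$. Glue the solid tori of each $Q_x$ to the corresponding ports, using the parametrizations. Let $M_T$ be the interior of the resulting manifold.
\end{de}

The zero section of $Q_x$ fits together with one or two disks $\eta(D^2\times\{p_n\})$ to form an oriented topological sphere $S_x\subset M_T$. We also write $x$ for its homology class.

\begin{prop}\label{homeo}
The manifold $M_T$ is homeomorphic to $M$. The labels form a basis of $H_2(M_T)$, with $x\cdot x=-1$ and $x\cdot y=0$ for $x\ne y$.
\end{prop}

\begin{proof}
Let $M_T^0$ be constructed in the same way, with the standard handle $D^2\times\R^2$ in place of $H$. Copies of $\eta$ give a homeomorphism $M^0_T\to M_T$. In $M_T^0$, each $Q_x$ fits together with one or two sets $D^2\times D_n$ to form a copy of $Q$. Thus, the spheres $S_x$ form a locally finite family of disjoint smooth spheres of square $-1$. Blow them all down, and call the result $U$. It suffices to show that $U$ is diffeomorphic to $\R^4$, since any two infinite closed discrete subsets of $\R^4$ are related by an orientation-preserving diffeomorphism.

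Let $K\subset M_T^0$ be compact. Choose a finite subtree with vertex set $V$, such that $v\in V$ whenever $K$ meets the handle at $v$, and $\partial x\subset V$ whenever $K$ meets $Q_x$. Choose a large round disk $\Delta\subset\R^2$ whose boundary misses every $D_n$. Let $P$ be the union of the sets $D^2\times\Delta$ at the vertices $v\in V$, together with the copies of $Q$ that meet them. If $\Delta$ is large enough, then $K\subset\inter P$, and $\Delta$ contains both ports of each edge of the subtree.

The disk $\Delta$ is made from a central disk and the disks $D_n\subset\Delta$ by joining each $D_n$ to the central disk with one band, and then adding a collar. Accordingly, $P$ is made from 4-balls (one for each $v\in V$) and copies of $Q$ by boundary connected sums. These sums follow a tree, since $T$ has no cycles. Blowing down $Q$ gives a 4-ball, so blowing down $P$ also gives a 4-ball.

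Hence, $U$ is a nested union of smooth 4-balls, each in the interior of the next. By the disk theorem \cite{P}, the region between consecutive balls is a product $S^3\times I$. Thus, $U$ is diffeomorphic to $\R^4$.
\end{proof}

\begin{prop}\label{iso}
If $T$ and $T'$ are isomorphic, then $M_T$ and $M_{T'}$ are diffeomorphic, whichever bijections are chosen in Definition~\ref{MT}.
\end{prop}

\begin{proof}
An isomorphism induces a bijection of labels, and hence a permutation $\pi$ of the ports at each vertex. We realize $\pi$ by a diffeomorphism of $\R^2$ that carries each $D_n$ to $D_{\pi(n)}$ by translation. Choose smooth functions $\alpha,\beta,\gamma\co\R\to\R$ with $\alpha=n$ and $\beta=\pi(n)-n$ on $[n-\frac13,n+\frac13]$, and with $\gamma=n$ on $[\pi(n)-\frac13,\pi(n)+\frac13]$, for all $n$. Then apply in turn the shears
$$(u_1,u_2)\mapsto(u_1,u_2+\alpha(u_1)),\quad (u_1+\beta(u_2),u_2),\quad (u_1,u_2-\gamma(u_1)).$$
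These move $p_n$ to $(n,n)$, then to $(\pi(n),n)$, and then to $p_{\pi(n)}$.

Scaling the three functions gives a smooth path of diffeomorphisms from this composite to the identity. Its product with the identity on $S^1$ therefore extends over the collar of $\partial H$, and then by the identity over the rest of $H$. We obtain a diffeomorphism of $H$ that permutes the parametrized ports by $\pi$. Use one such map at each vertex. On each $Q_x$, use the identity or the diffeomorphism interchanging its solid tori, as required. These maps fit together.
\end{proof}

\section{Spheres that detect the tree}\label{Spheres}

We need the following facts about Seiberg-Witten basic classes of a closed, simply connected 4-manifold with $b^+>1$. They form a finite set of characteristic elements, invariant under orientation-preserving diffeomorphisms and under reversal of sign \cite{W}. The set is nonempty if the manifold is symplectic \cite{T2}. Finally, there is a theorem of Fintushel and Stern \cite[Theorem 1.3]{FSi}, in the case of no double points:
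\begin{quote}
Suppose $A$ is represented by an embedded sphere and $A\cdot A<0$. If $L$ is a basic class with $L\cdot A\ge-A\cdot A$, then $L+2A$ is a basic class.
\end{quote}
The next lemma is a variation on the familiar proof that such manifolds contain no essential sphere of square zero when they have a basic class.

\begin{lem}\label{SW}
Let $Z$ be a closed, simply connected, symplectic 4-manifold with $b^+>1$. Let $e_1,\dots,e_m$ be the exceptional classes of $Z\#m\CPb$. Suppose $B\in H_2(Z)$ satisfies $B\cdot B=0$, and that
$$A=B+\epsilon_1e_1+\dots+\epsilon_ne_n\qquad(1\le n\le m,\ \epsilon_i=\pm1)$$
is represented by an embedded sphere in $Z\#m\CPb$. Then $B=0$.
\end{lem}

\begin{proof}
The blowup is symplectic, so it has a basic class $L$. After reversing its sign if necessary, $L\cdot B\ge0$. Each $L\cdot e_i$ is odd. Reflection in $e_i$ is induced by a diffeomorphism and fixes $H_2(Z)$. So without changing the component of $L$ in $H_2(Z)$, we can arrange that $L\cdot\epsilon_ie_i\ge1$ for all $i\le n$. Then $L\cdot A\ge n=-A\cdot A$, so $L'=L+2A$ is a basic class.

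The component of $L'$ in $H_2(Z)$ is that of $L$ plus $2B$. Moreover, $L'\cdot B=L\cdot B\ge0$, so the argument can be repeated indefinitely. Since there are only finitely many basic classes and $H_2(Z)$ is torsion-free, $B=0$.
\end{proof}

Define a homomorphism $\rho$ from $H_2(M_T)$ to the free abelian group on the vertices of $T$ by
$$\rho(x)=\sum_{v\in\partial x}v.$$
It counts algebraically how often a class passes over each handle.

\begin{prop}\label{obstruct}
Let $A=\pm x_1\pm\dots\pm x_n$, where $n\ge1$ and the $x_i$ are distinct labels. If $A$ is represented by a smoothly embedded sphere in $M_T$, then $\rho(A)=0$.
\end{prop}

\begin{proof}
Choose a compact set $K\subset M_T$ containing the given sphere, the spheres $S_{x_i}$, and a 3-chain realizing the homology between them. Let $\Lambda$ be the finite set of labels $x$ for which $Q_x$ meets $K$. Choose a finite set $V$ of vertices containing $\partial x$ for each $x\in\Lambda$, and containing each $v$ for which $H_v$ meets $K$. For a large disk $\Delta\subset\R^2$, the set $K$ lies in the interior of
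$$P=\bigcup_{v\in V}H_v(\Delta)\ \cup\ \bigcup_{x\in\Lambda}Q_x,$$
where $H_v(\Delta)$ is the copy of $\eta(D^2\times\Delta)$ in $H_v$. We assume $\inter\Delta$ contains the disks $D_n$ of all ports used by labels in $\Lambda$. We will smoothly embed the interior of $P$ in a blowup of the manifold $Z$ that Proposition~\ref{closed} associates to $V$.

Identify $H_v$ with $\eta_v(D_+\times\R^2)\subset Z$. The core circle of its $n^{\rm th}$ port bounds the smooth disk $\eta_v(D_-\times\{p_n\})$, which lies on the other side of $\partial H_v$. The framing of the port extends over this disk. These disks are mutually disjoint.

For a vertex label $x\in\Lambda$, let $G_x$ be the disk at its port. For an edge $x\in\Lambda$, let $G_x$ be the annulus obtained by tubing together the disks at its two ports, respecting their orientations. The tube should follow an arc that misses all the sets $H_v(\Delta)$. Such an arc exists: the complement of $\bigcup_v\eta_v(S^2\times\Delta)$ in $Z$ is connected, and each disk can be joined to this complement by a path in $\eta_v(\inter D_-\times\R^2)$. By general position, the finitely many arcs can be chosen disjoint, with interiors missing the finitely many disks in use. The surfaces $G_x$ are then disjoint, and have Euler number zero relative to the port framings.

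Blow up one interior point of each $G_x$, creating an exceptional class $e_x$. The proper transform of $G_x$ has relative Euler number $-1$. Hence, a tubular neighborhood of it that agrees with the ports along its boundary is a copy of $Q_x$, attached to the handles exactly as in Definition~\ref{MT}. This gives the required embedding. It sends $S_x$ to a sphere in the class
$$\sum_{v\in\partial x}s_v-e_x.$$

Write $\rho(A)=\sum_vk_vv$. The given smooth sphere is sent to a smooth sphere in the class $B\mp e_{x_1}\mp\dots\mp e_{x_n}$, where $B=\sum_vk_vs_v$. By Proposition~\ref{closed}, $B\cdot B=0$, so $B=0$ by Lemma~\ref{SW}. Since the classes $s_v$ are linearly independent, every $k_v$ vanishes.
\end{proof}

In particular, no $M_T$ contains a smooth sphere of square $-1$. On the other hand, two opposite passages over the same handle can be cancelled without entering its exotic part.

\begin{prop}\label{exist}
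If $x$ and $y$ are distinct vertex labels at the same vertex, then $x-y$ is represented by a smoothly embedded sphere. If $z$ is an edge with endpoints $v$ and $w$, and $x,y$ are vertex labels at $v,w$ respectively, then the same is true of $z-x-y$.
\end{prop}

\begin{proof}
In the first case, the zero sections of $Q_x$ and $Q_y$ are disks bounded by circles $S^1\times\{p_m\}$ and $S^1\times\{p_n\}$ in the same $\partial H_v$. Choose an arc $\delta\subset\R^2$ from $p_m$ to $p_n$. Join the disks by the annulus $S^1\times\delta$, pushed into the collar of $\partial H_v$. This gives a smooth sphere. Suitably oriented, it differs from the cycle $S_x-S_y$ by a cycle in the contractible space $H_v$.

In the second case, the zero section of $Q_z$ is an annulus. Join one of its boundary circles to the disk in $Q_x$ in the same way inside $H_v$, and the other to the disk in $Q_y$ inside $H_w$.
\end{proof}

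We are ready to recover the tree.

\begin{thm}\label{main}
For every countably infinite tree $T$, the smooth manifold $M_T$ is homeomorphic to $M=\R^4\#\infty\CPb$. The manifolds $M_T$ and $M_{T'}$ are diffeomorphic if and only if the trees $T$ and $T'$ are isomorphic.
\end{thm}

\begin{proof}
By Propositions~\ref{homeo} and~\ref{iso}, it remains to show that a diffeomorphism $M_T\to M_{T'}$ yields an isomorphism of trees. Such a diffeomorphism preserves orientation, since both intersection forms are negative definite. The classes of square $-1$ are precisely the labels and their negatives. Hence, the diffeomorphism induces a bijection $\sigma$ from the labels of $T$ to those of $T'$.

Call a finite set of labels {\em spherical} if some signed sum of its elements is represented by a smoothly embedded sphere. Both $\sigma$ and its inverse preserve spherical sets.

If $\{x,y\}$ is a spherical set with two elements, then $\partial x=\partial y$ by Proposition~\ref{obstruct}. Distinct edges have distinct pairs of endpoints, so $x$ and $y$ are vertex labels at the same vertex. The converse holds by Proposition~\ref{exist}. Thus, $\sigma$ carries vertex labels to vertex labels, and induces a bijection between the vertices of $T$ and those of $T'$.

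Now let $x$ and $y$ be vertex labels at distinct vertices $v$ and $w$. If $\{x,y,z\}$ is a spherical set with three elements, then $\rho(z)=\pm v\pm w$ by Proposition~\ref{obstruct}, so $z$ is an edge from $v$ to $w$. Conversely, such an edge gives a spherical set by Proposition~\ref{exist}. Hence, $v$ and $w$ are adjacent if and only if $\{x,y\}$ lies in a spherical set with three elements. The bijection of vertices is therefore an isomorphism.
\end{proof}

\section{Smoothings and countable structures}\label{Borel}

To speak of Borel maps we must fix a space of manifolds. In dimension 4, every PL manifold has a compatible smoothing, and two smooth manifolds are diffeomorphic if and only if their Whitehead triangulations are PL homeomorphic. We therefore encode smooth 4-manifolds as combinatorial manifolds with vertices in $\N$. These form a Borel subset of the Cantor space of all collections of finite subsets of $\N$. By the {\em smoothings of $M$} we mean those that are homeomorphic to $M$.

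We first record the upper bound. It comes from the usual duality between a space and its lattice of functions, and we claim no novelty for it.

\begin{prop}\label{upper}
Diffeomorphism of smooth 4-manifolds is Borel reducible to isomorphism of countable structures.
\end{prop}

\begin{proof}
For a combinatorial manifold $K$, call a subdivision {\em rational} if its vertices have rational barycentric coordinates. Let $\mathcal A(K)$ be the set of compactly supported functions $|K|\to\R$ that are affine on each simplex of some rational subdivision, with rational values at its vertices. We regard it as a structure under rational linear combinations, $\max$, and the operation $f\mapsto\min(f,1)$. Each element is specified by finite data, so this is a countable structure whose tables are Borel functions of $K$.

If $K$ and $K'$ are PL homeomorphic, they have isomorphic subdivisions. Moving each vertex slightly within the open simplex containing it, we can make both subdivisions rational. The simplicial isomorphism then identifies $\mathcal A(K)$ with $\mathcal A(K')$.

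For the converse, we show that each nonzero map $\chi\co\mathcal A(K)\to\R$ preserving the operations is evaluation at a point. Choose $f\ge0$ with $\chi(f)>0$. The nonnegative elements of $\ker\chi$ have a common zero $p$, for otherwise, by compactness of the support of $f$, one of them would dominate $f$. Let $g\ge0$, and let $q$ be rational. If $\chi(g)<q\chi(f)$, then $\max(g-qf,0)\in\ker\chi$, so $g(p)\le qf(p)$. Similarly, $\chi(g)>q\chi(f)$ implies $g(p)\ge qf(p)$. Thus, $\chi$ is a positive multiple of evaluation at $p$, and the operation $\min(\,\cdot\,,1)$ forces the multiple to be 1.

It follows that an isomorphism $\mathcal A(K)\to\mathcal A(K')$ is given by composition with a bijection $|K'|\to|K|$. This bijection and its inverse pull back barycentric coordinates to PL functions, so it is a PL homeomorphism.
\end{proof}

\begin{cor}\label{complete}
Diffeomorphism of smoothings of $M$ is Borel complete. In particular, it is not a Borel relation, and diffeomorphism of arbitrary smooth 4-manifolds is Borel reducible to it.
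\end{cor}

\begin{proof}
Friedman and Stanley \cite{FrS} proved that isomorphism of trees with vertex set $\N$ is Borel complete, and that Borel complete relations are not Borel. (See also \cite[Chapter 13]{Gao}.) By Theorem~\ref{main} and Proposition~\ref{upper}, it suffices to triangulate $M_T$ as a Borel function of $T$.

Fix triangulations of $H$, $Q_1$ and $Q_2$ in which the parametrized solid tori are full subcomplexes, all triangulated in the same way. Fix an enumeration of all possible labels for trees on $\N$. At each vertex, assign the labels that occur to the ports in this order. Gluing as in Definition~\ref{MT} gives a combinatorial manifold with boundary. Its vertices come from a fixed countable set, so they inherit an enumeration. Add the collar $\partial\times[0,\infty)$, with the standard product triangulation determined by that enumeration, and number all vertices in a fixed way. The result is a triangulation of $M_T$. The presence of any given simplex is a Borel condition on $T$, as required.
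\end{proof}

\end{document}
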